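\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsthm,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title{The Critical Window of the Ising Perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The capacity of the Ising perceptron is the largest number of independent Gaussian half-spaces, taken in order, whose intersection contains a vertex of the $N$-dimensional cube. It is known to be linear in $N$ and to have a sharp threshold. We determine the width of the critical window: for every fixed margin the capacity has variance $\Theta(N)$, and its most likely value has probability $\Theta(N^{-1/2})$. Thus the classical model behaves quite differently from the symmetric perceptron, whose window is bounded. The same holds for the spherical perceptron, also with negative margin, and for every set of unit vectors whose Gaussian width is of order $\sqrt N$. The proofs do not use the location of the threshold.
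\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a non-empty set of unit vectors in $\real^N$, let $\kappa\in\real$, and let $g_1,g_2,\ldots$ be independent standard Gaussian vectors in $\real^N$. The set of \emph{solutions} of the first $M$ constraints with \emph{margin} $\kappa$ is
\[ S_M=\{\sigma\in\Sigma:\ \ip{g_a}{\sigma}>\kappa \text{ for all } a\le M\}, \]
and the \emph{capacity} is $T=T(\kappa)=\max\{M: S_M\neq\emptyset\}$. The \emph{Ising perceptron} is the case of the cube $\Sigma=\{\pm N^{-1/2}\}^N$, and the \emph{spherical perceptron} is the case of the whole unit sphere. The \emph{critical window} is the range of $M$ in which $\prob(S_M\ne\emptyset)$ falls from $1-\delta$ to $\delta$, for a fixed $\delta\in(0,1/2)$.

The width of the window is known for only a few random constraint satisfaction problems, and the answers differ widely. For the spherical perceptron with $\kappa=0$, the formula of Wendel~\cite{We} (see also Cover~\cite{Co}) shows that $T$ is negative binomial, with mean and variance $2N$. For random $k$-SAT, Wilson~\cite{Wi} proved that the window has width $\Omega(\sqrt n)$, and it was recently shown that the first unsatisfiable prefix has variance $\Theta(n)$ for every $k\ge3$~\cite{OA1,OA2}. At the other extreme is the symmetric perceptron of Aubin, Perkins and Zdeborov\'a~\cite{APZ}, where the constraints on the cube are $|\ip{g_a}{\sigma}|\le\kappa$. Its threshold was established by Perkins and Xu~\cite{PX} and by Abbe, Li and Sly~\cite{ALS}. Altschuler~\cite{Al1} then showed that its window has width $O(\ln N)$, and Sah and Sawhney~\cite{SS} that it is bounded.

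In this paper we study the window of the Ising perceptron itself. For $\kappa=0$, Krauth and M\'ezard~\cite{KM} predicted that $T/N$ tends to $0.833\ldots$. Bounds of linear order were obtained by Kim and Roche~\cite{KR} and by Talagrand~\cite{Ta}. Ding and Sun~\cite{DS} proved the predicted lower bound and Huang~\cite{Hu} the upper bound, each subject to a numerical condition. That the window has width $o(N)$ was shown by Xu~\cite{Xu} for $\pm1$ constraint vectors, and by Nakajima and Sun~\cite{NS} for a class of models which includes ours. Altschuler~\cite{Al2} proved related zero-one laws for general $\Sigma$. To our knowledge the order of the window has remained open, and it was not known whether its width tends to infinity. The same is true of the spherical perceptron with $\kappa<0$, a non-convex model studied in connection with jamming~\cite{FP,MZZ}. Our main theorem settles both cases.

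\begin{thm}\label{MAIN}
Fix $\kappa\in\real$, and let $\Sigma$ be the cube or the sphere. Then, as $N\to\infty$,
\[ \Var T=\Theta(N)\qquad\text{and}\qquad \max_M\prob(T=M)=\Theta(N^{-1/2}). \]
The critical window has width $\Theta(\sqrt N)$ for every fixed $\delta\in(0,1/2)$.
\end{thm}

We deduce this from results about an arbitrary $\Sigma$. The \emph{Gaussian width} of a non-empty set $U$ of unit vectors is $w(U)=\expec\sup_{\sigma\in U}\ip{g_1}{\sigma}$. Throughout we put
\[ D=w(\Sigma)^2 . \]
We always have $D\le N$, and $D\ge 2N/\pi$ for the cube and the sphere. In the next three statements $c$ and $C$ are positive constants depending only on $\kappa$.

\begin{thm}\label{CONC}
For every $\Sigma$ and every $x\geq0$,
\[ \prob(|T-\expec T|\ge x)\le C\exp\Big[-c\min\Big\{\frac{x^2}{D+1},\,x\Big\}\Big]. \]
\end{thm}

\begin{prop}\label{EXP}
If $D\ge C$, then $cD\le\expec T\le CD$.
\end{prop}

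\begin{thm}\label{NONCONC}
For every $\Sigma$ with $D>0$ and every integer $M$, we have $\prob(T=M)\le C\sqrt N/D$.
\end{thm}

Note that Theorems~\ref{CONC} and~\ref{NONCONC} match whenever $D=\Theta(N)$. Some lower bound on $D$ is needed for non-concentration. If $\Sigma$ is an orthonormal basis and $\kappa=0$, then $T$ is the maximum of $N$ independent geometric variables, so its window is bounded, although $D\to\infty$.

The proof of Theorem~\ref{NONCONC} follows the scheme by which Glebov, Liebenau and Szab\'o~\cite[Theorem~1.4]{GLS} proved non-concentration of the domination number of sparse random graphs. They perturb the input so slightly that its distribution is hardly affected, and show that the perturbation moves the optimum nevertheless. A general form of this principle, including Gaussian rescalings, is due to Chatterjee~\cite{Ch}. In~\cite{GLS} the perturbation deletes a few edges, and its effect is read off from isolated edges or from edges that are crucial for a dominating set. Wilson's argument similarly uses clauses that play no role. Our model is dense and has no such local features.

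Instead we stretch one vector, the sum $g_1+\dots+g_M$, by a factor $1+O(N^{-1/2})$. This is within its natural fluctuation, and it raises all the margins $\ip{g_a}{\sigma}$ of a solution simultaneously, by an amount of order $N^{-1/2}$. We then convert margin into constraints. A small rotation of the sum into a new constraint vector leaves the distribution exactly invariant, and it buys one constraint for a margin of order $1/N$. Both steps need the \emph{average} margin of every solution to be bounded away from zero. This is obvious for $\kappa>0$ but needs an argument in general. In the symmetric perceptron a common shift of the margins does not help, which is consistent with its bounded window.

\subsection*{Notation and structure of the paper.}
From now on $c,C,c_0,C_0,\ldots$ are positive constants that depend only on an upper bound for $|\kappa|$; those without a subscript may change from line to line. We write $\mu(\kappa)=\expec T(\kappa)$, which is non-increasing in $\kappa$. The letters $z,z_1,z_2,\ldots$ denote standard normal variables and $\Phi$ their distribution function.

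We use two standard facts, for which see~\cite{BLM}. If $f$ is a $\lambda$-Lipschitz function of a standard Gaussian vector and $x\ge 0$, then
\begin{equation}\label{gauss}
\prob(f\ge\expec f+x)\le e^{-x^2/2\lambda^2}\quad\text{and}\quad\prob(f\le\expec f-x)\le e^{-x^2/2\lambda^2}.
\end{equation}
If $\lambda=1$, then the Gaussian isoperimetric inequality gives
\begin{equation}\label{iso}
\prob(f\le x-1)\le\Phi\big(\Phi^{-1}(\prob(f\le x))-1\big)\quad\text{for all } x\in\real.
\end{equation}
Both apply with $\lambda=1$ to $f(g)=\sup_{\sigma\in U}\ip{g}{\sigma}$. We also use repeatedly that if $\bar g$ is the mean of $g_1,\ldots,g_M$, then $\sqrt M\bar g$ is a standard Gaussian vector independent of $(g_a-\bar g)_{a\le M}$.

\emph{We may assume that $\Sigma$ is finite.} Indeed, take finite sets $\Sigma_1\subseteq\Sigma_2\subseteq\cdots$ whose union is dense in $\Sigma$. Their widths converge to $w(\Sigma)$. As the constraints are strict inequalities, their capacities increase to that of $\Sigma$. None of our constants depends on $|\Sigma|$, so all bounds pass to the limit.

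In Section~\ref{sec:conc} we prove Theorem~\ref{CONC}. Section~\ref{sec:exp} contains the proof of Proposition~\ref{EXP} and the lower bound on the average margin. In Section~\ref{sec:non} we prove Theorems~\ref{NONCONC} and~\ref{MAIN}, and Section~\ref{sec:end} lists some open problems.

\section{Concentration}\label{sec:conc}

A set of large width is very unlikely to be destroyed by a single constraint, while a set of small width does not survive many. Together these two facts show that one constraint has a bounded effect on $T$. Estimates for adding one constraint go back to Talagrand~\cite{Ta} and are central in~\cite{Xu,NS}; for $k$-SAT compare~\cite{AM,OA1}. Our first lemma is a version of Gordon's escape theorem~\cite{Go}.

\begin{lem}\label{kill}
There is $\beta=\beta(\kappa)\in(0,1]$, non-decreasing in $\kappa$, with the following property. If $U$ is a finite set of unit vectors with $w(U)\le\beta\sqrt k$, then
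\[ \prob\big(\exists\,\sigma\in U:\ \ip{g_a}{\sigma}>\kappa\text{ for all }a\le k\big)\le e^{-\beta k}. \]
\end{lem}

\begin{proof}
Let $\varphi(y)=(\kappa-y)_+$ and $b=\expec\varphi(z)>0$, and put $\beta=\min\{b/4,\,b^2/8,\,1\}$. Consider
\[ Z=\max_{\sigma\in U}\sum_{a\le k}\big(b-\varphi(\ip{g_a}{\sigma})\big). \]
On the event in question $Z\ge kb$. Let $\varepsilon_1,\ldots,\varepsilon_k$ be independent uniform signs. By symmetrization and the contraction principle for the $1$-Lipschitz function $\varphi$ (see~\cite[Chapter~11]{BLM}),
\[ \expec Z\le2\,\expec\max_{\sigma\in U}\sum_a\varepsilon_a\varphi(\ip{g_a}{\sigma})\le2\,\expec\max_{\sigma\in U}\sum_a\varepsilon_a\ip{g_a}{\sigma}=2\sqrt k\,w(U)\le\frac{kb}2 . \]
Since $Z$ is a $\sqrt k$-Lipschitz function of $(g_1,\ldots,g_k)$, \eqref{gauss} gives $\prob(Z\ge kb)\le e^{-b^2k/8}$.
\end{proof}

Note that $T$ is the number of $M\ge1$ with $S_M\ne\emptyset$. Define $S^a_M$ like $S_M$ but without the $a$-th constraint, and let $T^a$ be the number of $M\ge1$ with $S_M^a\neq\emptyset$. Then $T^a\ge T$, and $T^a$ does not depend on $g_a$. Let $\cF_a$ be the $\sigma$-field generated by $g_1,\ldots,g_a$.

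\begin{lem}\label{oneconstraint}
For all $a,k\ge1$ we have $\prob(T^a-T>k\mid\cF_{a-1})\le Ce^{-ck}$.
\end{lem}

\begin{proof}
We condition on $\cF_{a-1}$. The difference $T^a-T$ counts the $M\ge a$ with $S_M^a\ne\emptyset=S_M$. Let $\nu$ be the first $M\ge a$ such that $S_M^a$ is empty or has width at most $\beta\sqrt k$. This is a stopping time for the vectors $g_b$ with $b\neq a$. By Lemma~\ref{kill}, $S^a_{\nu+k}=\emptyset$ with probability at least $1-e^{-\beta k}$, and then no $M\ge\nu+k$ is counted.

If $\nu>a$, then $S^a_{\nu-1}$ has width greater than $\beta\sqrt k$ and is independent of $g_a$. By~\eqref{gauss}, it contains a vector satisfying the $a$-th constraint, except with probability at most $\exp[-(\beta\sqrt k-\kappa)_+^2/2]$. In that case $S_{\nu-1}\ne\emptyset$, so no $M<\nu$ is counted. Outside the two exceptional events we have $T^a-T\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CONC}]
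Let $M_0=\lceil (D+1)/\beta^2\rceil$. By Lemma~\ref{kill},
\begin{equation}\label{far}
\prob(T\ge k)\le e^{-\beta k}\qquad\text{for all }k\ge M_0 .
\end{equation}
Thus $\widetilde T=\min\{T,M_0\}$ differs from $T$ by a variable with an exponential tail and bounded mean, and it suffices to prove the theorem for $\widetilde T$.

Write $\widetilde T-\expec\widetilde T=\sum_{a\le M_0}\xi_a$, where $\xi_a=\expec(\widetilde T\mid\cF_a)-\expec(\widetilde T\mid\cF_{a-1})$. Put $\Delta_a=\min\{T^a,M_0\}-\widetilde T$, so that $0\le\Delta_a\le T^a-T$. As $T^a$ does not depend on $g_a$,
\[ \xi_a=\expec(\Delta_a\mid\cF_{a-1})-\expec(\Delta_a\mid\cF_a). \]
Lemma~\ref{oneconstraint} and Jensen's inequality give $\expec(e^{c|\xi_a|}\mid\cF_{a-1})\le C$. Since $\xi_a$ has conditional mean zero, it follows that $\expec(e^{\lambda\xi_a}\mid\cF_{a-1})\le e^{C\lambda^2}$ for $|\lambda|\le c$. Hence
\[ \expec\exp\big[\lambda(\widetilde T-\expec\widetilde T)\big]\le e^{C\lambda^2M_0}\qquad\text{for }|\lambda|\le c, \]
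and the theorem follows from Markov's inequality by optimizing $\lambda$.
\end{proof}

\section{Expectation}\label{sec:exp}

In this section we study the function $\mu$. All our lower bounds on it come from constructing solutions with a probability that is exponentially small, but with a small exponent. The first part of the next observation shows that this is enough.

\begin{obs}\label{dict}\
\begin{enumerate}
\item[$(i)$] Let $0<\delta\le1$ and $D\ge1/\delta$. If $\prob(T\ge M)\ge e^{-\delta D}$, then $\mu(\kappa)\ge M-C\sqrt\delta D$.
\item[$(ii)$] Let $z_1,\ldots,z_m$ be independent with mean $\bar z=\frac1m\sum_a z_a$, and let $L\ge2$. Then
\[ \prob\big(\min_a(z_a-\bar z)\ge-2L\big)\ge\exp\big[-4me^{-L^2/2}\big]. \]
\end{enumerate}
\end{obs}

\begin{proof}
Part $(i)$ is Theorem~\ref{CONC} with $x=(M-\mu(\kappa))_+$. In part $(ii)$ the event holds whenever all $|z_a|\le L$, which has probability at least $(1-2e^{-L^2/2})^m$.
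\end{proof}

\subsection{The order of the capacity}

\begin{proof}[Proof of Proposition~\ref{EXP}]
The upper bound follows from~\eqref{far}. For the lower bound, let $L\ge 2+|\kappa|$ be a large constant, $\alpha=1/(64L^2)$ and $M=\lfloor\alpha D\rfloor$. Let $\bar g$ be the mean of $g_1,\ldots,g_M$, and let $\sigma\in\Sigma$ maximize $\ip{\bar g}{\sigma}$. If $D$ is large, then by~\eqref{gauss} with probability at least $1/2$ we have $\ip{\bar g}{\sigma}\ge\sqrt D/(2\sqrt M)\ge4L$.

The vector $\sigma$ is independent of $(g_a-\bar g)_a$. So by Observation~\ref{dict}$(ii)$, with conditional probability at least $\exp[-4Me^{-L^2/2}]$ we also have $\ip{g_a-\bar g}{\sigma}\ge-2L$ for all $a\le M$, and then $\sigma\in S_M$. Therefore $\prob(T\ge M)\ge e^{-\delta D}$ for large $D$, where $\delta=5\alpha e^{-L^2/2}$. Choosing $L$ so large that $C\sqrt\delta\le\alpha/4$ in Observation~\ref{dict}$(i)$, we obtain $\mu(\kappa)\ge\alpha D/2$.
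\end{proof}

\subsection{Trading margin for constraints}

We now show that lowering the margin increases the capacity at a nearly linear rate.

\begin{lem}\label{trade}
There is a constant $C_0$ such that for every sufficiently small $\eta>0$, and $D$ large in terms of $\eta$,
\[ \mu\big(\kappa-C_0\eta\ln(1/\eta)\big)\ge\mu(\kappa)+\eta D . \]
\end{lem}

\begin{proof}
Let $M=\lfloor\mu(\kappa)-D^{2/3}\rfloor$. Then $cD\le M\le CD$ by Proposition~\ref{EXP}, and $\prob(S_M\ne\emptyset)\to1$ as $D\to\infty$ by Theorem~\ref{CONC}. Let $\sigma^*\in\Sigma$ maximize $\min_{a\le M}\ip{g_a}{\sigma}$. Put $u=M^{-1/2}\sum_{a\le M}g_a$, and write
\[ y_a=\ip{g_a}{\sigma^*},\qquad \bar y=\frac1M\sum_{a\le M}y_a=\frac{\ip{u}{\sigma^*}}{\sqrt M}. \]

We first show that $\bar y$ is often bounded away from zero. Let $\sigma^a$ maximize $\min_{b\le M,\,b\ne a}\ip{g_b}{\sigma}$. Almost surely the numbers $\ip{g_b}{\sigma}$ are all distinct, so these maximizers are unique. As $\sigma^a$ is independent of $g_a$, the variable $z_a=\ip{g_a}{\sigma^a}$ is standard normal. Moreover $y_a\ge z_a$. Otherwise $\sigma^a\neq\sigma^*$ would be strictly better than $\sigma^*$, both on the $a$-th constraint and on the minimum over the others. If $S_M\ne\emptyset$ and $z_a\le\kappa-1$, then even $y_a>\kappa\ge z_a+1$. Hence, for large $D$,
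\[ \expec y_a\ge\expec z_a+\Phi(\kappa-1)-\prob(S_M=\emptyset)\ge 2c_0,\qquad\text{where } c_0=\Phi(\kappa-1)/4 . \]
So $\expec\bar y\ge2c_0$. On the other hand $\bar y\le Z=\max_{\sigma\in\Sigma}\ip{u}{\sigma}/\sqrt M$, and~\eqref{gauss} shows that $\expec Z^2\le C$ and $\prob(Z>C)\to0$. By the Cauchy--Schwarz inequality, $\prob(\bar y\ge c_0)\ge c_0^2/\expec Z^2$. Altogether, with probability at least $c$,
\begin{equation}\label{good}
\min_{a\le M}y_a>\kappa\qquad\text{and}\qquad c_0\le\bar y\le C .
\end{equation}

Next we add $m=\lceil3\eta D\rceil$ constraints. Put $v=m^{-1/2}\sum_{M<a\le M+m}g_a$ and $L=2\sqrt{\ln(1/\eta)}$. Define $\theta\in(0,\pi/2)$ by $\sin\theta=(3L/c_0)\sqrt{m/M}$, so that $\sin^2\theta\le C\eta\ln(1/\eta)$. Let
\[ u'=u\cos\theta-v\sin\theta,\qquad v'=u\sin\theta+v\cos\theta, \]
and set
\[ g_a'=g_a+\frac{u'-u}{\sqrt M}\quad(a\le M),\qquad g_a'=g_a+\frac{v'-v}{\sqrt m}\quad(M<a\le M+m). \]
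We have rotated the two normalized sums and kept the centred vectors of both groups. Therefore $g'_1,\ldots,g'_{M+m}$ are again independent standard Gaussian vectors.

Condition on $g_1,\ldots,g_M$ satisfying~\eqref{good}. By Observation~\ref{dict}$(ii)$, with probability at least $\frac12\exp[-4m\eta^2]$ we have $|\ip{v}{\sigma^*}|\le1$ and $\ip{g_a-v/\sqrt m}{\sigma^*}\ge-2L$ for all $M<a\le M+m$. On this event, for $a\le M$,
\[ \ip{g_a'}{\sigma^*}\ge y_a-(1-\cos\theta)\bar y-M^{-1/2}>\kappa-C_0\eta\ln(1/\eta)=:\kappa' , \]
while for $a>M$ and small $\eta$,
\[ \ip{g_a'}{\sigma^*}\ge-2L+c_0\sqrt{M/m}\,\sin\theta-1=L-1>\kappa' . \]
Thus $\prob(T(\kappa')\ge M+m)\ge\exp[-13\eta^3D]$ for large $D$. Observation~\ref{dict}$(i)$ now gives $\mu(\kappa')\ge M+m-C\eta^{3/2}D\ge\mu(\kappa)+\eta D$.
\end{proof}

\subsection{The average margin}

The next lemma says that near the threshold the problem has no solution once the mean of the constraint vectors is subtracted, even if the margin is slightly relaxed. Otherwise, giving up $\eta D$ constraints and restoring the mean would gain a margin of order $\sqrt\eta$, which is more than Lemma~\ref{trade} allows.

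\begin{lem}\label{gap}
There is a constant $\gamma>0$ such that the following holds for large $D$. Let $|M-\mu(\kappa)|\le\gamma D$, let $\bar g$ be the mean of $g_1,\ldots,g_M$, and let $B$ be the event that some $\sigma\in\Sigma$ satisfies
\begin{equation}\label{centred}
\ip{g_a-\bar g}{\sigma}>\kappa-\gamma\qquad\text{for all }a\le M.
\end{equation}
Then $\prob(B)\le e^{-\gamma D}$.
\end{lem}

\begin{proof}
Let $\eta>0$ be a small constant and $\gamma=\eta^4$. The other constants in this proof do not depend on $\eta$. Put $m=\lceil\eta D\rceil$ and $M'=M-m$, so that $cD\le M'\le CD$. Let $\bar g'$ be the mean of $g_1,\ldots,g_{M'}$.

If $\sigma$ satisfies~\eqref{centred}, then
\[ M'\ip{\bar g'-\bar g}{\sigma}=-\sum_{M'<a\le M}\ip{g_a-\bar g}{\sigma}\le m(|\kappa|+1), \]
and hence, for a suitable $C_1$,
\begin{equation}\label{centred2}
\ip{g_a-\bar g'}{\sigma}>\kappa-C_1\eta\qquad\text{for all }a\le M .
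\end{equation}
Let $U$ be the set of $\sigma\in\Sigma$ which satisfy the inequalities in~\eqref{centred2} for $a\le M'$. The set $U$, the vector $\bar g'$ and the last $m$ constraint vectors are mutually independent. Let $\beta=\beta(\kappa-2)$, and let $W$ be the event that $U\ne\emptyset$ and $w(U)>\beta\sqrt m$.

Suppose first that $W$ fails. If $U=\emptyset$, then $B$ fails. Otherwise $w(U)\le\beta\sqrt m\le\sqrt{M'}/2$, so by~\eqref{gauss} we have $\ip{\bar g'}{\sigma}\ge-1$ for all $\sigma\in U$, except with probability $e^{-M'/8}$. In that case, by~\eqref{centred2}, any witness of $B$ lies in $U$ and satisfies the last $m$ constraints with margin $\kappa-2$. Lemma~\ref{kill} then gives
\begin{equation}\label{BW}
\prob(B)\le\prob(W)+e^{-M'/8}+e^{-\beta m}.
\end{equation}

Suppose now that $W$ holds. By~\eqref{gauss}, with probability at least $1/2$ some $\sigma\in U$ has
\[ \ip{\bar g'}{\sigma}\ge\frac\beta2\sqrt{m/M'}\ge2c_1\sqrt\eta . \]
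For small $\eta$, this $\sigma$ satisfies the first $M'$ constraints with margin $\kappa_1=\kappa+c_1\sqrt\eta$. So $\prob(T(\kappa_1)\ge M')\ge\prob(W)/2$.

Assume that $\prob(W)\ge2e^{-\eta^3D}$. Then Observation~\ref{dict}$(i)$ yields
\[ \mu(\kappa_1)\ge M'-C\eta^{3/2}D\ge\mu(\kappa)-3\eta D . \]
For small $\eta$ we have $\kappa_1-4C_0\eta\ln(1/4\eta)\ge\kappa$. Lemma~\ref{trade}, applied with $\kappa_1$ and $4\eta$, therefore gives
\[ \mu(\kappa)\ge\mu(\kappa_1)+4\eta D\ge\mu(\kappa)+\eta D, \]
a contradiction. Hence $\prob(W)<2e^{-\eta^3D}$, and~\eqref{BW} gives $\prob(B)\le4e^{-\eta^3D}\le e^{-\gamma D}$.
\end{proof}

\section{Non-concentration}\label{sec:non}

We shall condition on the centred constraint vectors. What remains is a statement about just two Gaussian vectors: the normalized sum $u$ of the constraints so far, and the next constraint $v$.

\begin{prop}\label{two}
Let $\Sigma$ be a finite set of unit vectors in $\real^N$, let $\tau>0$ and $t:\Sigma\to[\tau,\infty)$. Let $u,v$ be independent standard Gaussian vectors, and put $S(u)=\{\sigma\in\Sigma:\ip{u}{\sigma}>t(\sigma)\}$. Let $E$ be the event that $S(u)\ne\emptyset$ but $\ip{v}{\sigma}\le\kappa$ for all $\sigma\in S(u)$. Then
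\[ \prob(E)\le\frac{C\sqrt N}{\tau^2}+Ce^{-cN}. \]
\end{prop}

The proof needs the following bound on the amount by which a Gaussian sequence first exceeds a level.

\begin{lem}\label{overshoot}
Let $\sigma_1,\ldots,\sigma_n$ be unit vectors and $v$ a standard Gaussian vector. Let $Y=\ip{v}{\sigma_i}$ for the first $i$ with $\ip{v}{\sigma_i}>\kappa-1$, and $Y=0$ if there is no such $i$. Then $\expec Y_+\le C$.
\end{lem}

\begin{proof}
Put $X_j=\max_{i\le j}\ip{v}{\sigma_i}$ and $w_j=\expec X_j$. Then $w_1=0$ and
\[ 0\le w_{j+1}-w_j\le\expec\ip{v}{\sigma_{j+1}-\sigma_1}_+<1 . \]
Given $L>2|\kappa|$, let $j$ be the largest index with $w_j\le L/2$. If $j<n$, then $w_j>L/2-1$. Now $Y>L$ implies either that $X_j>L$, or that $j<n$ and $X_j\le\kappa-1$. So~\eqref{gauss} gives
\[ \prob(Y>L)\le e^{-L^2/8}+e^{-(L/2-\kappa)^2/2}, \]
and we integrate over $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
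Put $A=4|\kappa|+2$. We may assume that $\tau>A$ and that $N$ is large, as otherwise the bound is trivial. For $s\in\{0,1\}$ let
\[ f_s=f_s(u,v)=\max\Big(\{0\}\cup\Big\{\frac{\ip{u}{\sigma}}{t(\sigma)}:\ \sigma\in\Sigma,\ \ip{v}{\sigma}>\kappa-s\Big\}\Big). \]
Thus $f_0\le f_1$. For $\ell>0$ put $h(\ell)=\prob(f_0\le\ell<f_1)$. We prove the three inequalities
\begin{equation}\label{three}
\prob(E)\le Ch(1),\qquad h(1)\le C\sqrt N\int_{1/2}^2h(\ell)\,d\ell+Ce^{-cN},\qquad\int_{1/2}^2h(\ell)\,d\ell\le\frac{C}{\tau^2},
\end{equation}
which together imply the proposition.

\medskip\noindent
{\bf Near misses.}
Fix $u$. If $S(u)=\emptyset$, then neither $E$ nor $\{f_0\le1<f_1\}$ occurs. Otherwise let $F$ be the distribution function of $\max_{\sigma\in S(u)}\ip{v}{\sigma}$. The two events then have conditional probabilities $F(\kappa)$ and $F(\kappa)-F(\kappa-1)$, respectively.

Write $F(\kappa)=\Phi(x)$. As $S(u)\neq\emptyset$, we have $x\le\kappa$. The function $\Phi$ is log-concave, so $\Phi(x-1)/\Phi(x)$ increases with $x$. By~\eqref{iso},
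\[ F(\kappa-1)\le\Phi(x-1)\le\frac{\Phi(\kappa-1)}{\Phi(\kappa)}F(\kappa)\le(1-c)F(\kappa). \]
Averaging over $u$ gives the first inequality in~\eqref{three}.

\medskip\noindent
{\bf Stretching.}
Write $u=\rho\hat u$ with $\rho=|u|$. The variable $\rho$ is independent of $(\hat u,v)$, and its density is bounded by an absolute constant. Since $f_s(u,v)=\rho f_s(\hat u,v)$, the event $\{f_0\le\ell<f_1\}$ is the event $\{\rho/\ell\in J\}$, where
\[ J=\{r>0:\ rf_0(\hat u,v)\le1<rf_1(\hat u,v)\}. \]
Let $J'=J\cap[\frac23\sqrt N,\frac32\sqrt N]$, and let $|J'|$ be its length. By~\eqref{gauss}, $\rho$ lies outside $[\frac23\sqrt N,\frac32\sqrt N]$ with probability at most $Ce^{-cN}$. Hence
\[ h(1)\le C\,\expec|J'|+Ce^{-cN}. \]
With probability at least $1/2$ we have $\rho\in[\frac34\sqrt N,\frac43\sqrt N]$. In that case $\rho/r\in[1/2,2]$ for all $r\in J'$, and the substitution $\ell=\rho/r$ gives
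\[ \int_{1/2}^2\mathbf 1\{\rho/\ell\in J\}\,d\ell\ge\int_{J'}\frac{\rho}{r^2}\,dr\ge\frac{|J'|}{3\sqrt N}. \]
So $\expec|J'|\le6\sqrt N\int_{1/2}^2h(\ell)\,d\ell$, which proves the second inequality in~\eqref{three}. (A radial argument of this type appears in Nazarov's bound on Gaussian perimeter~\cite{Na}.)

\medskip\noindent
{\bf Rotating.}
Let $\psi(x)=\min\{\max\{x,1/2\},2\}$, so that
\begin{equation}\label{layer}
\int_{1/2}^2h(\ell)\,d\ell=\expec\psi(f_1)-\expec\psi(f_0).
\end{equation}
Define $\theta\in(0,\pi/2)$ by $\sin\theta=A/\tau$, and put $u'=u\cos\theta-v\sin\theta$ and $v'=u\sin\theta+v\cos\theta$. Then $f_0'=f_0(u',v')$ has the same distribution as $f_0$.

Given $u$, list $\Sigma$ in decreasing order of $\ip{u}{\sigma}/t(\sigma)$, and let $Y$ be the variable of Lemma~\ref{overshoot} for this list. Suppose that $f_1>1/2$, and let $\sigma$ be the first vector of the list with $\ip{v}{\sigma}>\kappa-1$. Then $\ip{v}{\sigma}=Y$ and $\ip{u}{\sigma}=f_1t(\sigma)>\tau/2$. Therefore
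\[ \ip{v'}{\sigma}>\frac A2-|\kappa|-1\ge\kappa . \]
So $\sigma$ is admissible in the definition of $f_0'$, and
\[ f_0'\ge\frac{\ip{u'}{\sigma}}{t(\sigma)}\ge f_1\cos\theta-\frac{AY_+}{\tau^2}. \]
The function $\psi$ is non-decreasing and $1$-Lipschitz, and $\psi(x\cos\theta)\ge\psi(x)-2(1-\cos\theta)$ for $x\ge0$. Since $1-\cos\theta\le A^2/\tau^2$, we obtain
\[ \psi(f_0')\ge\psi(f_1)-\frac{2A^2+AY_+}{\tau^2}. \]
This also holds, trivially, when $f_1\le1/2$. We take expectations and use Lemma~\ref{overshoot} and~\eqref{layer}. This gives the third inequality in~\eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NONCONC}]
We may assume that $D$ is large. Let $\gamma$ be given by Lemma~\ref{gap}; decreasing it if necessary, we have $\gamma D\le\mu(\kappa)/2$ by Proposition~\ref{EXP}. If $|M-\mu(\kappa)|>\gamma D$, then $\prob(T=M)\le Ce^{-cD}$ by Theorem~\ref{CONC}, and we are done.

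Otherwise $M\ge cD$. Let $\bar g$ be the mean of $g_1,\ldots,g_M$, and put $u=\sqrt M\bar g$, $v=g_{M+1}$ and
\[ t(\sigma)=\sqrt M\Big(\kappa-\min_{a\le M}\ip{g_a-\bar g}{\sigma}\Big). \]
Then $S_M=S(u)$, and $\{T=M\}$ is exactly the event $E$ of Proposition~\ref{two}. The function $t$ and the event $B$ of Lemma~\ref{gap} depend only on $(g_a-\bar g)_{a\le M}$, which is independent of $(u,v)$. If $B$ fails, then $t(\sigma)\ge\gamma\sqrt M$ for all $\sigma\in\Sigma$. Conditioning on the centred vectors, we conclude that
\[ \prob(T=M)\le e^{-\gamma D}+\frac{C\sqrt N}{\gamma^2M}+Ce^{-cN}\le\frac{C\sqrt N}{D}, \]
where the last step uses $D\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Here $2N/\pi\le D\le N$. Theorem~\ref{CONC} gives $\Var T\le CN$. By Chebyshev's inequality, the window has width $O(\sqrt N)$, and some value of $T$ has probability at least $c/\sqrt N$. By Theorem~\ref{NONCONC}, no value has probability more than $C/\sqrt N$. So an interval that contains $T$ with probability at least $1-2\delta$ has at least $c(1-2\delta)\sqrt N$ elements. This gives the lower bounds on the window and on the variance.
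\end{proof}

\section{Concluding remarks and open problems}\label{sec:end}

Theorem~\ref{MAIN} gives the order of the fluctuations but not their law. For the cube, Theorems~\ref{CONC} and~\ref{NONCONC} show that $(T-\expec T)/\sqrt N$ is tight, and that each of its subsequential limits has a bounded density and sub-Gaussian tails. We expect the limit to exist and to be normal, as it is in Wendel's case. Our arguments do not prove this.

We used the Gaussian distribution of the constraints in an essential way. It would be interesting to prove Theorem~\ref{MAIN} for vectors $g_a$ with independent $\pm1$ entries, the setting of~\cite{KR,Ta,Xu}. The column sums can still be biased at little cost there, but doing so lowers some margins while it raises others.

Finally, for a general set $\Sigma$ our results place the width of the window between constant multiples of $D/\sqrt N$ and $\sqrt{D+1}$. The upper bound is attained when $\kappa=0$ and $\Sigma$ is the unit sphere of a subspace. We do not know which further parameter of $\Sigma$ determines the width when $D=o(N)$.

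\end{document}
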